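\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{defi}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand\labelenumi{(\roman{enumi})}

\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Eng}{Eng}
\newcommand{\df}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fz}{\mathfrak{z}}

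\title[Integrable geodesic flows on nilpotent groups]{Classification of integrable geodesic flows on nilpotent groups: rank two and generic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider simply connected nilpotent Lie groups with left-invariant subRiemannian or Riemannian metrics, and we ask when the geodesic flow is Liouville integrable with real-analytic integrals. For distributions of rank two we give the complete answer. In each dimension $n\geq 5$ there are exactly two integrable structures: the jet space and a truncation of a twisted loop algebra of $\mathfrak{so}(3)$. In arbitrary rank we prove that either every metric is integrable or almost none is. The first case occurs exactly when the group has step at most two, has an abelian subgroup of codimension one, or is the product of the Cartan group and an abelian group. As consequences, we find Lie groups with no integrable left-invariant Riemannian metric, and we show that a generic rank two distribution in dimension at least seven carries no integrable metric. The proofs rest on a symplectic reduction along complex null directions.
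\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we study which nilpotent Lie groups have an integrable geodesic flow. Let $G$ be a connected, simply connected nilpotent Lie group of dimension $n$, with Lie algebra $\g$. A \emph{left-invariant subRiemannian structure} on $G$ is given by a subspace $\Delta\subseteq\g$ that generates $\g$ and by a scalar product on $\Delta$. Its \emph{rank} is $\dim\Delta$, and the Riemannian case $\Delta=\g$ is allowed. The geodesic flow is the flow on $T^*G$ of the \emph{normal Hamiltonian}
\begin{equation}\label{e H}
H:=\frac12\sum_i h_{X_i}^2,\qquad h_X(\lambda):=\langle\lambda,X\rangle,
\end{equation}
where the $X_i$'s form a left-invariant orthonormal frame of $\Delta$. We call the structure \emph{integrable} if $H$ has $n$ real-analytic prime integrals on $T^*G$ that are in involution and are independent at some point. The integrals are not assumed to have any invariance.

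The problem goes back to Montgomery, Shapiro and Stolin \cite{MSS}. They found a Carnot group of step $3$ whose reduced flow is not algebraically integrable, and they expected non-integrability to be generic in step larger than $2$. Further non-integrable examples are certain Riemannian metrics on unitriangular groups \cite{BG}, the free Carnot groups of step at least $4$ \cite{LS}, and the jet space $J^2(\R^2,\R)$ \cite{BD2}. See also the numerical study \cite{BBKM}. Kruglikov, Vollmer and Lukes-Gerakopoulos \cite{KVL} examined groups of rank $2$ up to dimension $8$. They integrated several of them, and for others they excluded the missing integral in low degrees by a computer-assisted proof. On the positive side, the jet spaces $J^k(\R,\R)$ are integrable \cite{BD1}, and so are all groups with two-dimensional coadjoint orbits \cite{BB}. Our starting point is the work of Bravo-Doddoli, Le Donne and Paddeu \cite{BLP}. They obtained by symplectic reduction a sufficient condition for integrability in metabelian groups, and applied it to groups with an abelian subgroup of codimension one and to Engel-type groups.

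These results concern particular groups or families. Here we classify the integrable structures of rank two, and the groups on which a generic metric is integrable, with no restriction on the step or the dimension.

We first describe two families of Carnot groups, both indexed by their dimension $n\geq2$. The Lie algebra $\mathfrak j_n$ has a basis $X,Y_0,\dots,Y_{n-2}$ whose only non-trivial brackets are $[X,Y_i]=Y_{i+1}$, for $i<n-2$. Its group $J_n$, with $X,Y_0$ orthonormal, is the jet space $J^{n-2}(\R,\R)$. For the second family, identify $\mathfrak{so}(3)$ with $(\R^3,\times)$, with standard basis $E_1,E_2,E_3$. Let $\fl\subseteq\mathfrak{so}(3)[\sigma]$ be the subalgebra with ordered basis
\begin{equation}\label{e loop}
\sigma E_1,\ \sigma E_2,\quad \sigma^2E_3,\quad \sigma^3E_1,\ \sigma^3E_2,\quad\sigma^4E_3,\quad\dots
\end{equation}
Let $\mathfrak k_n$ be the quotient of $\fl$ by the span of all but the first $n$ of these vectors. We denote by $K_n$ its group, with $\sigma E_1,\sigma E_2$ orthonormal. For $n\leq 4$ we have $K_n\simeq J_n$. For $n\geq5$ the two groups have different growth vectors. The group $K_5$ is the Cartan group $F_{23}$, that is, the free nilpotent group of rank $2$ and step $3$.

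\begin{Theorem}\label{t rank2}
Let $G$ be a simply connected nilpotent Lie group of dimension $n$ with a left-invariant subRiemannian structure of rank $2$. The structure is integrable if and only if there is a Lie group isomorphism from $G$ to $J_n$ or to $K_n$ that preserves the distribution and the scalar product. In this case the prime integrals can be chosen polynomial.
\end{Theorem}

The group $G$ is not assumed to be metabelian, nor to be a Carnot group. Low-dimensional members of the family $K_n$ were known to be integrable, see \cite{KVL}. For general $n$ this follows from the classical Adler--Kostant--Symes scheme \cite{AvM}. The main content of Theorem \ref{t rank2} is that there are no other examples. In particular, the non-integrability indicated in \cite{KVL} holds for integrals of every degree.

In arbitrary rank we prove a dichotomy, which confirms the expectation of \cite{MSS} for generic metrics and identifies all the exceptions.

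\begin{Theorem}\label{t generic}
Let $G$ be a simply connected nilpotent Lie group. Consider the conditions:
\begin{enumerate}
\item $G$ has step at most $2$;
\item $G$ has an abelian Lie subgroup of codimension $1$;
\item $G\simeq F_{23}\times\R^k$ for some $k\geq0$.
\end{enumerate}
If one of them holds, then every left-invariant subRiemannian structure on $G$ is integrable, with polynomial prime integrals. If none of them holds, then for every generating subspace $\Delta\subseteq\g$ the integrable scalar products on $\Delta$ lie in a countable union of proper algebraic subsets. In particular, they form a meagre set of measure zero.
\end{Theorem}

The first assertion is essentially known, see \cite{MSS,BB,BLP}. We include a short proof because we want polynomial integrals. The second assertion shows that in step at least $4$ the codimension-one condition of \cite{BLP} is necessary, as well as sufficient, for all metrics to be integrable.

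The main idea in both proofs is to reduce with respect to a complex one-parameter subgroup that is \emph{not} a symmetry of $H$. In rank two we have $2H=h_eh_f$, where $e:=X_1+iX_2$ and $f:=X_1-iX_2$. On the complex hypersurface $\{h_e=0\}$ the trajectories run along cosets $g\exp(ze)$, and the Hamilton equations become a single polynomial equation $\dot z=P(z)$. Near a simple root $a$ of $P$ the solutions are periodic, with complex period $2\pi i/P'(a)$. Adapting Poincar\'e's averaging argument (see \cite{Kozlov}), we show that integrability forces the periods at different roots to Poisson commute. Letting the roots collide, we turn this condition into identities in $\g$. Either there is an abelian ideal of codimension one, or $e$ and $f$ satisfy the Serre relations of the affine algebra $A_1^{(1)}$. For Theorem \ref{t generic} we apply the same argument to perturbations of $h_eh_f$.

Integrability passes to asymptotic cones and to tangent cones. Therefore Theorem \ref{t rank2} gives obstructions that do not depend on the metric. We write $\gr\fq$ for the graded Lie algebra associated with the lower central series of $\fq$.

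\begin{Cor}\label{c nometric}
Let $G$ be a simply connected nilpotent Lie group that admits an integrable left-invariant structure, Riemannian or subRiemannian of any rank. Then for every quotient $\fq$ of $\g$ with $\dim\fq/[\fq,\fq]=2$, the algebra $\gr\fq$ is isomorphic to $\mathfrak j_m$ or to $\mathfrak k_m$, where $m=\dim\fq$. In particular, in every dimension $n\geq6$ there are nilpotent groups with no integrable left-invariant Riemannian metric.
\end{Cor}

\begin{Cor}\label{c manifolds}
Let $M$ be an $n$-dimensional subRiemannian manifold of rank $2$, and assume that the growth vector is constant near $x_0\in M$. Assume that the normal Hamiltonian has $n$ prime integrals in involution that are independent at some point of $T^*_{x_0}M$, and that are either real-analytic, or smooth and polynomial in the momenta. Then the tangent cone of $M$ at $x_0$ is $J_n$ or $K_n$. In particular, the growth vector at $x_0$ is obtained by truncating at the value $n$ one of the sequences
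\[
(2,3,4,5,6,\dots),\qquad (2,3,5,6,8,9,11,12,\dots).
\]
\end{Cor}

At a generic point of a generic rank $2$ distribution in dimension $n\geq7$, the fourth entry of the growth vector is at least $7$. Such a distribution therefore carries no metric that is integrable in the sense of Corollary \ref{c manifolds}, not even locally.

Some regularity of the integrals is needed for the problem to be meaningful. In a Carnot group the generator $Z$ of the dilations satisfies $\{H,h_Z\}=2H$. Hence $\{h_Z=0\}$ is a global cross-section of the flow on $\{H>0\}$, and smooth prime integrals can be prescribed freely on compact parts of it. We also point out that our results concern prime integrals only. We do not prove that the non-integrable flows have positive entropy after reduction.

\subsection{Organization of the paper}
Section \ref{s prel} contains the preliminaries. In Section \ref{s reduction} we perform the reduction and obtain two necessary conditions for integrability. Their algebraic consequences are derived in Section \ref{s algebra}. In Section \ref{s integrable} we construct the prime integrals in the integrable cases. Theorems \ref{t rank2} and \ref{t generic} are proved in Section \ref{s proofs}, and the two corollaries in Section \ref{s cones}. Section \ref{s examples} collects some examples. In Appendix \ref{s appendix} we pass from analytic to polynomial integrals.

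\section{Preliminaries}\label{s prel}

\subsection{Complete systems of prime integrals}
We normalize the Poisson bracket so that $\{h_X,h_Y\}=h_{[X,Y]}$ and $\{h_X,\varphi\}=X\varphi$ for functions $\varphi$ on the base. We identify the symmetric algebra $S(\g)$ with the polynomials on $\g^*$, and with their left-invariant extensions to $T^*G$. Thus $H\in S^2\Delta$. A function on $T^*G$ is \emph{polynomial} if it is so in exponential coordinates. Polynomials extend to $T^*G_\CC$, where $G_\CC$ is the complexification of $G$.

\begin{defi}
Let $H$ be a function on a symplectic manifold of dimension $2n$. A \emph{complete system} for $H$ is a family $F_1,\dots,F_n$ such that
\[
\{H,F_i\}=\{F_i,F_j\}=0\quad\text{for all } i,j,\qquad \df F_1\wedge\dots\wedge\df F_n\not\equiv0 .
\]
An element of $S^2\g_\CC$ is \emph{polynomially integrable} if it has a complete system of complex polynomials on $T^*G$.
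\end{defi}

We use the same definition when $H$ and the $F_i$'s are formal power series in a parameter $t$. The differential and the bracket treat $t$ as a constant. The next proposition is proved in Appendix \ref{s appendix}.

\begin{Prop}\label{p analytic}
If a left-invariant subRiemannian structure on $G$ is integrable, then its normal Hamiltonian has a complete system of real polynomials.
\end{Prop}

To take limits of complete systems we use a version of Ziglin's lemma \cite{Ziglin}.

\begin{lemma}\label{l ziglin}
Let $\mathbb K$ be a field of characteristic zero. Let $\mathcal R$ be a ring of polynomials, or a field of rational functions, in finitely many variables over $\mathbb K$. Let $F_1,\dots,F_m\in\mathcal R[[t]]$ satisfy $\df F_1\wedge\dots\wedge\df F_m\neq0$. Then $\mathbb K[t^{-1},F_1,\dots,F_m]\cap\mathcal R[[t]]$ contains $m$ series whose constant terms have independent differentials.
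\end{lemma}

\begin{proof}
We argue by induction on the order in $t$ of $\df F_1\wedge\dots\wedge\df F_m$. If it is zero, there is nothing to prove. Otherwise the constant terms $F^0=(F_1^0,\dots,F_m^0)$ are algebraically dependent, by the Jacobian criterion. Let $R\neq0$ be a polynomial of minimal degree with $R(F^0)=0$, and choose $j$ with $\partial_jR\neq0$. By minimality $\partial_jR(F^0)\neq0$. Replace $F_j$ with $t^{-1}R(F)\in\mathcal R[[t]]$. This multiplies the wedge product by $t^{-1}\partial_jR(F)$, so its order drops by one.
\end{proof}

Taking constant terms in the commutation relations, we get the following.

\begin{Cor}\label{c limit}
Let $\mathcal R$ be the ring of real polynomials on $T^*\R^n$. If $H_t\in\mathcal R[[t]]$ has a complete system in $\mathcal R[[t]]$, then its constant term has a complete system in $\mathcal R$.
\end{Cor}

\subsection{Nilpotent Lie algebras}
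Let $\g$ be a real or complex nilpotent Lie algebra, with lower central series $\g^1=\g$, $\g^{j+1}=[\g,\g^j]$. Recall that a subspace generates $\g$ if and only if it projects onto $\g/\g^2$. We call a pair $e,f\in\g$ \emph{admissible} if $e,f$ are linearly independent modulo $\g^2$. For such a pair we always write
\begin{equation}\label{e notation}
c:=[e,f],\qquad p:=[e,c],\qquad q:=[f,c],\qquad E:=\Span\{e,f,c\}.
\end{equation}
If $\fh$ is the subalgebra generated by $e$ and $f$, then
\begin{equation}\label{e facts}
\fh=E\oplus\fh^3,\qquad E\cap\g^2=\Span\{c\},\qquad [f,p]=[e,q].
\end{equation}
The sum is direct because $c\in\fh^3$ implies $\fh^2=\fh^3$, hence $\fh^2=0$. The last equality is the Jacobi identity.

\section{Symplectic reduction along a null direction}\label{s reduction}

Fix an admissible pair $e,f\in\g_\CC$. For $u\in\g_\CC$ and $z\in\CC$ set $u(z):=\exp(z\ad_e)u$. Given $\lambda\in\g_\CC^*$ with $\lambda(e)=0$, consider the polynomials
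\[
P(z):=\lambda(f(z)),\qquad U(z):=\lambda(u(z)).
\]
If $a\neq b$ are simple roots of $P$, we set
\begin{equation}\label{e Omega}
\Omega_u:=\lambda\big([\,u(a)-\alpha f(a),\ u(b)-\beta f(b)\,]\big),\qquad
\alpha:=\frac{U'(a)}{P'(a)},\quad \beta:=\frac{U'(b)}{P'(b)}.
\end{equation}

\begin{defi}
The pair $(e,f)$ \emph{satisfies} $(\mathrm A)$ if $\Omega_{[e,f]}=0$ for all $\lambda,a,b$ as above. The triple $(e,f,u)$ \emph{satisfies} $(\mathrm B)$ if $\Omega_u=0$ for all $\lambda,a,b$ as above such that $U(a)=-U(b)\neq0$.
\end{defi}

In condition (A) we have $u(z)=f'(z)$ and $U=P'$.

\begin{Remark}\label{r shift}
By the choice of $\alpha$ we have $\lambda([e,u(a)-\alpha f(a)])=0$, and likewise at $b$. Hence $\Omega_u$ does not change if we add multiples of $e$ to $f$ or to $u$. Conditions $(\mathrm A)$ and $(\mathrm B)$ are also unaffected by rescaling $f$.
\end{Remark}

For a subspace $\Delta\subseteq\g$, let $\mathcal Z_d(\Delta)$ be the set of elements of $S^2\Delta_\CC$ that have a complete system of polynomials of degree at most $d$. The goal of this section is the following result.

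\begin{Theorem}\label{t obstruction}
Let $e,f\in\g_\CC$ be an admissible pair.
\begin{enumerate}
\item If $h_eh_f$ is polynomially integrable, then $(e,f)$ satisfies $(\mathrm A)$.
\item Assume that $e,f\in\Delta_\CC$ and that $\mathcal Z_d(\Delta)$ is Zariski dense in $S^2\Delta_\CC$ for some $d$. Then $(e,f)$ satisfies $(\mathrm A)$, and $(e,f,u)$ satisfies $(\mathrm B)$ for all $u\in\Delta_\CC$.
\end{enumerate}
\end{Theorem}

\subsection{The reduction in coordinates}
Choose a hyperplane $\fn\subseteq\g_\CC$ that contains $f$ and $\g_\CC^2$, but not $e$. It is an ideal, and we set $N:=\exp\fn$. The map $(g,z)\mapsto g\exp(ze)$ is a polynomial isomorphism from $N\times\CC$ to $G_\CC$. It gives a symplectic identification
\[
T^*G_\CC=T^*N\times T^*\CC,\qquad\text{with coordinates }(y,z,\zeta).
\]
Let $\lambda=\lambda(y)\in\fn^*$ be the left trivialization of $y\in T^*N$, extended to $\g_\CC$ by $\lambda(e)=0$. For $u\in\fn$ we have $g\exp(ze)\exp(\tau u)=g\exp(\tau u(z))\exp(ze)$. Therefore
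\[
h_e=\zeta,\qquad h_u=\lambda(u(z))\quad\text{for } u\in\fn,\qquad h_eh_f=\zeta P(y,z).
\]
In particular $T^*N$ is the symplectic reduction of $\{h_e=0\}$.

Let $Q\in S^2\g_\CC$ and $k\in\CC$. A simple root $a$ of $P$ is locally a holomorphic function of $\lambda\in\fn^*$. So is
\begin{equation}\label{e I}
I_a:=\operatorname*{Res}_{z=a}\frac{k-Q(y,z,0)}{P(y,z)}=\frac{k-Q(y,a,0)}{P'(a)}.
\end{equation}

\begin{Prop}\label{p residues}
Let $r\geq1$ be an integer. Assume that $H_t:=h_eh_f+t^rQ$ has a complete system of formal power series in $t$ with polynomial coefficients. Then $\{I_a,I_b\}=0$ on $T^*N$, for all $k$ and all simple roots $a,b$ of $P$.
\end{Prop}

\begin{proof}
\emph{Step 1: restriction to an energy level.} Regard $k$ as an indeterminate, and let $\mathcal R:=\CC(y,z,k)$. Since $P\neq0$ in $\mathcal R$, the equation $\eta P+Q(y,z,t^r\eta)=k$ has a unique solution $\eta\in\mathcal R[[t]]$. Its constant term is
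\[
\eta^0=\frac{k-Q(y,z,0)}{P}.
\]
For $F\in\mathcal R[\zeta][[t]]$, let $\tilde F\in\mathcal R[[t]]$ be obtained by substituting $\zeta=t^r\eta$. Setting $S:=\zeta-t^r\eta$, we can write
\[
F=\tilde F+SB_F,\qquad H_t=t^rk+SW,\qquad \tilde W=P+O(t),
\]
with $B_F,W\in\mathcal R[\zeta][[t]]$. Let $F_1,\dots,F_n$ be the complete system. Modulo $S$ we have $0=\{H_t,F_i\}\equiv \tilde W\{S,\tilde F_i\}$. The right-hand side does not depend on $\zeta$, so $\{S,\tilde F_i\}=0$. In other words, each $\tilde F_i$ solves
\begin{equation}\label{e transport}
\partial_z\Phi=t^r\{\eta,\Phi\}.
\end{equation}
Here the bracket is the one of $T^*N$, since neither argument depends on $\zeta$. Using $\{S,\tilde F_i\}=0$ we also get $0=\{F_i,F_j\}\equiv\{\tilde F_i,\tilde F_j\}$ modulo $S$. Hence the $\tilde F_i$'s are in involution.

\emph{Step 2: independence.} The map $F\mapsto\tilde F$ is injective on $\CC[y,z,\zeta][[t]]$. Indeed, if $F\neq0$ and $w$ is a new variable, then $F|_{\zeta=t^rw}$ is a non-zero series in $t$. Its lowest coefficient is a polynomial in $(y,z,w)$, and it does not vanish at $w=\eta^0$ because $\eta^0$ is transcendental over $\CC(y,z)$.

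Thus a non-zero $n\times n$ minor of the Jacobian matrix of $(F_i)$ stays non-zero after the substitution. The map $(y,z,k)\mapsto(y,z,t^r\eta)$ has Jacobian determinant $t^r\partial_k\eta\neq0$. Hence the Jacobian matrix of $(\tilde F_i)$ with respect to $(y,z,k)$ has rank $n$, and the one with respect to $(y,z)$ has rank at least $n-1$.

We apply Lemma \ref{l ziglin}, with $\mathbb K=\CC(k)$, to $n-1$ independent series among the $\tilde F_i$'s. We obtain solutions $\Phi_i=\sum_j\Phi_i^jt^j$ of \eqref{e transport}, for $i=1,\dots,n-1$, that are in involution and whose constant terms are independent as functions of $(y,z)$.

\emph{Step 3: averaging.} The coefficients of $t^0$ and $t^r$ in \eqref{e transport} give
\[
\partial_z\Phi_i^0=0,\qquad \partial_z\Phi_i^r=\{\eta^0,\Phi_i^0\}.
\]
The derivative of a rational function of $z$ has no residues. So, for generic $(y,k)$, integrating the second equation on a small circle around $a$ gives $\{I_a,\Phi_i^0\}=0$.

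For generic $k$, the $\Phi_i^0$'s are $n-1$ independent functions in involution on $T^*N$, which has dimension $2(n-1)$. At a generic point their differentials span a Lagrangian subspace. This subspace must then contain $\df I_a$, and likewise $\df I_b$. Hence $\{I_a,I_b\}=0$ for generic $(y,k)$, and by continuity wherever $I_a$ and $I_b$ are defined.
\end{proof}

\subsection{The necessary conditions}

\begin{proof}[Proof of Theorem \ref{t obstruction}]
For functions of $\lambda\in\fn^*$, the bracket of $T^*N$ is $\{I,I'\}=\lambda([\df I,\df I'])$. Differentiating $\lambda(f(a))=0$ gives $\df a=-f(a)/P'(a)$. Hence, for $u\in\fn$,
\begin{equation}\label{e dU}
\df\big(U(a)\big)=u(a)-\alpha f(a),\qquad \{U(a),U(b)\}=\Omega_u.
\end{equation}

For (i), apply Proposition \ref{p residues} with $Q=0$ and $k=1$. We get $\{P'(a),P'(b)\}=0$, which is (A) by \eqref{e dU}.

We now prove (ii). Being a complete system of degree at most $d$ is a locally closed algebraic condition on $(H,F_1,\dots,F_n)$. By Chevalley's theorem $\mathcal Z_d(\Delta)$ is constructible, so it contains a non-empty Zariski open set $\mathcal O$. Take $Q$ with $h_eh_f+Q\in\mathcal O$. Then $h_eh_f+\varepsilon Q\in\mathcal O$ for all but finitely many $\varepsilon\in\CC$. Thus the variety of pairs formed by $\varepsilon$ and a complete system of degree at most $d$ for $h_eh_f+\varepsilon Q$ dominates the $\varepsilon$-line. Its generic fiber has a point over the algebraic closure of $\CC(\varepsilon)$, hence over the field of Puiseux series in $\varepsilon$. Setting $\varepsilon=t^r$ for a suitable $r$, and multiplying by a power of $t$, we obtain a complete system as in Proposition \ref{p residues}.

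So $\{I_a,I_b\}=0$ for a Zariski dense set of $Q\in S^2\Delta_\CC$. For fixed $\lambda,a,b,k$ this bracket is a polynomial in $Q$, so it vanishes for every $Q\in S^2\Delta_\CC$. The choice $Q=0$ gives (A), as before. For (B), by Remark \ref{r shift} we may assume $u\in\Delta_\CC\cap\fn$. Fix $\lambda,a,b$ with $U(a)=-U(b)\neq0$. Take $Q=h_u^2$, and let $k$ be the value of $U(a)^2=U(b)^2$ at $\lambda$. The numerators of $I_a$ and $I_b$ in \eqref{e I} then vanish at $\lambda$, so at this point
\[
0=\{I_a,I_b\}=\frac{4\,U(a)U(b)}{P'(a)P'(b)}\,\Omega_u. \qedhere
\]
\end{proof}

\section{Consequences of the reduction}\label{s algebra}

In this section $\g$ is a complex nilpotent Lie algebra, and we use the notation \eqref{e notation}. Note that $f'(0)=c$, $f''(0)=p$, $f'''(0)=[e,p]$, and
\begin{equation}\label{e ff}
[f(-\delta),f(\delta)]=2\delta q+O(\delta^2).
\end{equation}

\subsection{Colliding roots}
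We will use twice the following elementary fact. If vectors $v_1(\delta),\dots,v_m(\delta)$ converge, as $\delta\to0$, to linearly independent vectors annihilated by $\lambda$, then there are covectors $\lambda_\delta\to\lambda$ that annihilate all the $v_i(\delta)$'s.

\begin{lemma}\label{l serre}
Let $(e,f)$ be an admissible pair that satisfies $(\mathrm A)$. If $p$ and $q$ are linearly independent, then $\ad_e^3f=0$.
\end{lemma}

\begin{proof}
Assume that $[e,p]=\ad_e^3f\neq0$. By \eqref{e facts} the vectors $e,f,c,p,q$ are independent. Since $\ad_e$ is nilpotent and the pair is admissible, so are $e,f,c,p,[e,p]$. Hence there is $\lambda$ that annihilates $e,f,c,p$ and is non-zero on both $q$ and $[e,p]$. Choose $\lambda_\delta\to\lambda$ annihilating
\[
e,\qquad f,\qquad \frac{f(\delta)-f(-\delta)}{2\delta},\qquad\frac{f(\delta)-2f+f(-\delta)}{\delta^2}.
\]
The polynomial associated with $\lambda_\delta$ is $P_\delta(z)=z(z^2-\delta^2)R_\delta(z)$, where $R_\delta\to R_0$ and $R_0(0)=\lambda([e,p])/6\neq0$. Take $a=-\delta$, $b=\delta$ and $u=c$ in \eqref{e Omega}. Then $\alpha$ and $\beta$ are the values of $P_\delta''/P_\delta'$ at $a$ and $b$, so $\delta\alpha\to-3$ and $\delta\beta\to3$. We have
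\[
\Omega_c=\lambda_\delta\big([f'(a),f'(b)]-\beta[f'(a),f(b)]-\alpha[f(a),f'(b)]+\alpha\beta[f(a),f(b)]\big).
\]
By \eqref{e ff} we get $\delta\,\Omega_c\to(3+3-18)\lambda(q)\neq0$, which contradicts (A).
\end{proof}

\begin{lemma}\label{l det}
Let $(e,f)$ be an admissible pair with $c\neq0$, and let $u\notin E$. Assume that $(\hat e,\hat f,u)$ satisfies $(\mathrm B)$ for every basis $\hat e,\hat f$ of $\Span\{e,f\}$. Then
\begin{equation}\label{e det}
p\cdot[f,u]=q\cdot[e,u]\qquad\text{in the symmetric algebra of the vector space }\g/(E+\CC u).
\end{equation}
\end{lemma}

\begin{proof}
Otherwise there is $\lambda$, annihilating $e,f,c,u$, for which the two linear forms $x\mapsto\lambda([x,c])$ and $x\mapsto\lambda([x,u])$ are independent on $\Span\{e,f\}$. A change of basis of this plane only rescales $c$. So we may assume that both forms are non-zero at $e$, and we set $\kappa:=\lambda([e,u])/\lambda(p)\neq0$. Choose $\lambda_\delta\to\lambda$ annihilating
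\[
e,\qquad f(\delta)+f(-\delta),\qquad\frac{f(\delta)-f(-\delta)}{2\delta},\qquad u(\delta)+u(-\delta).
\]
Then $P_\delta(z)=(z^2-\delta^2)R_\delta(z)$, where $R_\delta\to R_0$ and $R_0(0)=\lambda(p)/2$. Moreover
\[
U_\delta(\delta)=-U_\delta(-\delta)=\delta\big(\lambda([e,u])+o(1)\big).
\]
Thus (B) applies with $a=-\delta$ and $b=\delta$, for small $\delta\neq0$. We have $\delta\alpha\to-\kappa$ and $\delta\beta\to\kappa$. Expanding \eqref{e Omega} and using \eqref{e ff}, we get
\[
0=\lim_{\delta\to0}\delta\,\Omega_u=2\kappa\big(\lambda([f,u])-\kappa\lambda(q)\big).
\]
So the second linear form is $\kappa$ times the first one, a contradiction.
\end{proof}

\subsection{Abelian ideals}

\begin{lemma}\label{l abelian}
Let $V\subseteq\g$ be an abelian subalgebra not contained in $\g^2$, and let $e\notin V+\g^2$. Assume that:
\begin{enumerate}
\item $[Y,[Y,e]]=0$ for all $Y\in V$;
\item $(e,Y)$ satisfies $(\mathrm A)$ for all $Y\in V\setminus\g^2$;
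\item either $\dim V=1$, or $(e,Y,u)$ satisfies $(\mathrm B)$ for all $Y\in V\setminus\g^2$ and $u\in V$.
\end{enumerate}
Then the subalgebra $\fa$ generated by $\sum_{j\geq0}\ad_e^jV$ is abelian.
\end{lemma}

\begin{proof}
The algebra $\fa$ is an ideal of the nilpotent algebra $\fh:=\CC e\oplus\fa$. Assume that $[\fa,\fa]\neq0$. Then there is $\lambda$ that annihilates $e$ and $[\fh,[\fa,\fa]]$, but not $[\fa,\fa]$. The form $\omega(v,w):=\lambda([v,w])$ on $\fa$ is non-zero and $\ad_e$-invariant, and its kernel contains $[\fa,\fa]$. For $u,Y\in V$ define the polynomial $\varphi_{uY}(x):=\omega(u,Y(x))$. By invariance,
\begin{equation}\label{e phi}
\omega(u(a),Y(b))=\varphi_{uY}(b-a),\qquad \varphi_{Yu}(x)=-\varphi_{uY}(-x).
\end{equation}
We show that all these polynomials vanish. This gives $\omega=0$, a contradiction.

For $v\in\fa$ we may add to $\lambda$ a covector that equals $\omega(v,\cdot)$ on $\fa$ and vanishes at $e$. This does not change $\omega$. If $v=\ad_e^ju$, then by \eqref{e phi} it adds $(-1)^j\varphi_{uY}^{(j)}(z)$ to the polynomial $\lambda(Y(z))$. Note that the derivatives of a non-zero polynomial of degree $m$ span all the polynomials of degree at most $m$.

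\emph{Step 1: $\varphi_{YY}=0$ for all $Y\in V$.} By continuity we may assume $Y\notin\g^2$. The polynomial $\varphi:=\varphi_{YY}$ is odd, and $\varphi'(0)=0$ by (i). Suppose $\varphi\neq0$. Then $\deg\varphi\geq3$, so we can add any quadratic polynomial to $P(z)=\lambda(Y(z))$ without changing $\omega$. Fix $x\neq0$. We can thus arrange that
\[
P(z)=P_0(z)+\tau z(z-x),\qquad P_0(0)=P_0(x)=0,
\]
with $P_0$ fixed and $\tau$ arbitrarily large. Condition (A), with $a=0$ and $b=x$, reads
\[
-\varphi''(x)+(\beta-\alpha)\varphi'(x)+\alpha\beta\,\varphi(x)=0.
\]
As $\tau\to\infty$ we have $\alpha\to-2/x$ and $\beta\to2/x$. Hence $x^2\varphi''-4x\varphi'+4\varphi=0$ for all $x\neq0$, and so $\varphi\in\Span\{x,x^4\}$. This is impossible for an odd polynomial of degree at least $3$. If $\dim V=1$, the proof is complete.

\emph{Step 2: $\varphi_{uY}=0$ for all $u,Y\in V$.} Again we may assume $Y\notin\g^2$. Set $\psi:=\varphi_{uY}$. Polarizing Step 1 gives $\varphi_{Yu}=-\psi$, so $\psi$ is even by \eqref{e phi}. Moreover $\psi(0)=0$, since $V$ is abelian. Suppose that $\psi(x)\neq0$ for some $x$. Then $x\neq0$ and $\deg\psi\geq2$.

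By Step 1, the vectors $v=\ad_e^ju$ modify $P$ but not $U$, and the vectors $v=\ad_e^jY$ modify $U$ but not $P$. Hence we can arrange that
\[
P(z)=P_0(z)+\tau z(z-x),\qquad U(z)=U_0(z)+\tau(2z-x),
\]
where $P_0,U_0$ are fixed and vanish at $0$ and at $x$. Then $U(0)=-U(x)\neq0$. Condition (B), with $a=0$ and $b=x$, reads $(\alpha-\beta)\psi(x)=0$. Since $\alpha-\beta\to-4/x$ as $\tau\to\infty$, this is a contradiction.
\end{proof}

\section{The integrable cases}\label{s integrable}

We begin with the standard way of lifting prime integrals from $\g^*$ to $T^*G$.

\begin{lemma}\label{l lift}
Let $2r$ be the maximal dimension of the coadjoint orbits of $G$, and let $H\in S(\g)$. Assume that $A_1,\dots,A_r\in S(\g)$ commute with each other and with $H$, and that their restrictions to some coadjoint orbit are independent at some point. Then $H$ has a complete system of real polynomials on $T^*G$.
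\end{lemma}

\begin{proof}
Since $\g$ is nilpotent, there are $n-2r$ independent invariant polynomials $C_j$ on $\g^*$, see \cite[Chapter 4]{CG}. In the left trivialization $T^*G=G\times\g^*$, consider the $n$ polynomials
\[
A_i(\lambda),\qquad C_j(\lambda),\qquad A_i(\Ad_g^*\lambda).
\]
The last $r$ of them are right-invariant. They commute with each other and with all left-invariant functions. So the $n$ polynomials are prime integrals in involution.

Take a linear relation among their differentials at $(1,\lambda)$, with $\lambda$ generic. Only the right-invariant functions vary in the directions tangent to $G$, and their derivatives in these directions are those of the $A_i$'s along the orbit. So they do not occur in the relation. The remaining functions are independent at $\lambda$, because the $C_j$'s are independent and constant on the orbit.
\end{proof}

\begin{Prop}\label{p positive}
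If $G$ satisfies one of the conditions \emph{(i)--(iii)} of Theorem \ref{t generic}, then every normal Hamiltonian on $G$ has a complete system of real polynomials.
\end{Prop}

\begin{proof}
We check the hypothesis of Lemma \ref{l lift}, which is empty if $r=0$. In case (ii) each form $\lambda([\cdot,\cdot])$ has an isotropic hyperplane. In case (iii) its kernel has codimension at most $3$. In both cases $r\leq1$. If $r=1$ we take $A_1=H$, unless $H$ is an invariant polynomial, in which case any non-invariant polynomial works.

In case (i), let $V$ be the orthogonal complement of $\Delta\cap\g^2$ in $\Delta$. Then $\g=V\oplus\g^2$, and we write $\lambda=(v,\mu)\in V\oplus(\g^2)^*$. Up to a function of $\mu$, which is invariant, we have $H=\frac12|v|^2$. Define a skew-symmetric operator $T_\mu$ on $V$ by $\langle T_\mu x,x'\rangle=\mu([x,x'])$. Then $\{F,F'\}=\langle T_\mu\nabla_vF,\nabla_vF'\rangle$, and the orbits are the sets $(v+\operatorname{im}T_\mu)\times\{\mu\}$.

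Consider the linear equation $BT_\mu=T_\mu B$ for a symmetric operator $B$. Choose $\mu_0$ at which both this linear system and $T_\mu$ have maximal rank. The image of $T_{\mu_0}$ is an orthogonal sum of $r$ invariant planes, so there is a solution $B_0$ that acts on these planes by distinct scalars. By Cramer's rule, after clearing denominators, $B_0$ extends to a solution $B(\mu)$ that is polynomial in $\mu$. Set
\[
A_i:=\tfrac12\langle B(\mu)^{i-1}v,v\rangle,\qquad i=1,\dots,r.
\]
These functions commute with each other and with $H$, because each $T_\mu B(\mu)^j$ is skew-symmetric. By the Vandermonde determinant, they are independent at a generic point of the orbit $\operatorname{im}T_{\mu_0}\times\{\mu_0\}$.
\end{proof}

\begin{Prop}\label{p K}
The normal Hamiltonian of $K_n$ has a complete system of real polynomials.
\end{Prop}

\begin{proof}
We may assume $n\geq3$. Write $n=3r+\epsilon$ with $\epsilon\in\{0,1,2\}$. The step is $s=2r$ if $\epsilon=0$, and $s=2r+1$ otherwise. Let $\langle L,\xi\rangle$ be the constant coefficient of the Laurent polynomial $L(\sigma)\cdot\xi(\sigma)$. Through this pairing, $\mathfrak k_n^*$ is the span of the first $n$ vectors of \eqref{e loop}, with $\sigma$ replaced by $\sigma^{-1}$. For $m=1,\dots,s$, let $A_m(L)$ be the coefficient of $\sigma^{-2m}$ in $\frac12L\cdot L$. Then $A_1=H$.

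Write $\xi=\xi_++\xi_-$, where $\xi_+$ collects the positive powers of $\sigma$. The differential of $A_m$ at $L$ is $(\sigma^{2m}L)_+$. Both $\xi:=\sigma^{2m}L$ and $\xi':=\sigma^{2l}L$ are parallel to $L$, so
\[
\{A_m,A_l\}(L)=\langle L,\xi_+\times\xi'_+\rangle=\langle L,\xi_-\times\xi'_-\rangle=0.
\]
The last equality holds because only negative powers of $\sigma$ occur. If $m>r$, then $\xi_+=\xi$, and so $A_m$ is an invariant polynomial. When $\epsilon=2$ we have the further invariant $\langle L,\sigma^sE_2\rangle$. In all cases we have found $r+\epsilon=n-2r$ invariants.

We check that all these functions are independent. Set $(v,w):=(E_1,E_3)$ if $\epsilon=0$, and $(v,w):=(E_2,E_1)$ otherwise. Take $L=\sigma^{-1}v+\sigma^{-s}w$. The variation $\sigma^{1-2m}v$, for $m\leq r$, and the variation $\sigma^{s-2m}w$, for $r<m\leq s$, belong to $\mathfrak k_n^*$ and change $\frac12L\cdot L$ by $\sigma^{-2m}$ at first order. They do not change $\langle L,\sigma^sE_2\rangle$. This proves the independence.

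In particular the orbits have dimension at most $2r$. The orbit of $\sigma^{-s}w$ has dimension $2r$: the form $\langle\sigma^{-s}w,[\cdot,\cdot]\rangle$ pairs $\sigma^jv$ with $\sigma^{s-j}(w\times v)$ for the $r$ odd numbers $j<s$, and it is non-degenerate on the span of these vectors. So at a generic point the differentials of the $n-2r$ invariants span the annihilator of the tangent space to the orbit. Hence $A_1,\dots,A_r$ are independent along the orbit, and Lemma \ref{l lift} applies.
\end{proof}

\section{The classification}\label{s proofs}

\subsection{Rank two}
The next statement is slightly more general than what Theorem \ref{t rank2} requires. We will use it again in Section \ref{s cones}.

\begin{Prop}\label{p rank2}
Let $X_1,X_2\in\g$ be an admissible pair such that $h_{X_1}^2+h_{X_2}^2$ is polynomially integrable on $T^*G$. Let $\fh$ be the subalgebra generated by $X_1,X_2$, and let $m:=\dim\fh$. Then there is an isomorphism from $\fh$ to $\mathfrak j_m$ or to $\mathfrak k_m$ that sends $X_1,X_2$ to an orthonormal basis of the first layer.
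\end{Prop}

\begin{proof}
Set $e:=X_1+iX_2$ and $f:=X_1-iX_2$. By Theorem \ref{t obstruction}(i), both $(e,f)$ and $(f,e)$ satisfy (A).

Assume first that $[X_1,[X_1,X_2]]$ and $[X_2,[X_1,X_2]]$ are linearly dependent. After a rotation of the basis, we may assume that the second vector is zero. Since $f=e-2iX_2$, the pair $(e,X_2)$ satisfies (A) by Remark \ref{r shift}. Lemma \ref{l abelian}, with $V=\CC X_2$, shows that $X_2$ lies in an abelian ideal of $\fh_\CC$. So the vectors $Y_j:=\ad_{X_1}^jX_2$ commute. The non-zero ones, together with $X_1$, form a basis of $\fh$ with the brackets of $\mathfrak j_m$.

Assume now that the two vectors are independent. Lemma \ref{l serre}, applied to $(e,f)$ and to $(f,e)$, gives
\begin{equation}\label{e serre}
\ad_e^3f=\ad_f^3e=0.
\end{equation}
By the Gabber--Kac theorem, the complex Lie algebra with generators $e,f$ and relations \eqref{e serre} is the positive part of the affine algebra $A_1^{(1)}$. Its component of degree $j$ has dimension $2$ for odd $j$, and dimension $1$ for even $j$; see \cite[Theorems 9.11 and 7.4]{Kac}. The vectors $\sigma(E_1\pm iE_2)$ generate $\fl_\CC$ and satisfy \eqref{e serre}, and the homogeneous components $\fl_j$ of $\fl$ have the same dimensions. Hence \eqref{e serre} is a presentation of $\fl_\CC$. We obtain a surjective homomorphism $\fl\to\fh$ with $\sigma E_1\mapsto X_1$ and $\sigma E_2\mapsto X_2$.

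Let $\mathfrak i$ be its kernel, and let $s$ be the step of $\fh$. Then $\mathfrak i$ contains $\fl_{>s}:=\bigoplus_{j>s}\fl_j$, but not $\fl_s$. We have $[\fl_1,x]=\fl_{j+1}$ for every non-zero $x\in\fl_j$. So if an element of $\mathfrak i$ had its lowest component in degree $j<s$, then taking $s-j$ brackets with $\fl_1$ would give $\fl_s\subseteq\mathfrak i$. Therefore $\mathfrak i=W\oplus\fl_{>s}$ with $W\subsetneq\fl_s$. Either $W=0$, or $s$ is odd and $W$ is a line. In the second case a rotation about $E_3$, which is an automorphism of $\fl$ isometric on $\fl_1$, moves $W$ to $\R\sigma^sE_2$. In both cases $\fh\simeq\mathfrak k_m$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t rank2}]
The groups $J_n$ and $K_n$ have complete systems of polynomials by Propositions \ref{p positive} and \ref{p K}. Conversely, assume that the structure is integrable. An orthonormal basis of $\Delta$ is admissible, since otherwise $\g$ would be generated by one vector. We conclude by Propositions \ref{p analytic} and \ref{p rank2}.
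\end{proof}

\subsection{Generic metrics}

\begin{proof}[Proof of Theorem \ref{t generic}]
The first assertion is Proposition \ref{p positive}. For the second one, assume that $G$ has step at least $3$ and that the integrable scalar products on $\Delta$ do not lie in a countable union of proper algebraic subsets. We have to prove (ii) or (iii).

By Proposition \ref{p analytic}, some $\mathcal Z_d(\Delta)$ is Zariski dense in $S^2\Delta_\CC$. By Theorem \ref{t obstruction}(ii), conditions (A) and (B) hold for all admissible pairs in $\Delta_\CC$ and all $u\in\Delta_\CC$. So the lemmas of Section \ref{s algebra} are available. From now on all vectors are real.

Call a pair $e,f\in\Delta$ \emph{good} if it is admissible and $(p,q)\neq(0,0)$. This is a Zariski open condition, and it depends only on the plane spanned by $e,f$. Good pairs exist. Indeed, admissible pairs exist because $\g$ is not abelian. If $[e,[e,f]]$ vanished for all $e,f\in\Delta$, the trilinear map $[x,[x',x'']]$ would be alternating on $\Delta$. It would then vanish by the Jacobi identity, and $G$ would have step at most $2$. We distinguish two cases.

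\medskip
\emph{Case 1: $p$ and $q$ are linearly dependent for every good pair.} We prove (ii). Each good plane has a basis $e,f$ with $q=0$ and $p\neq0$. We claim that for such a basis
\begin{equation}\label{e rankone}
[f,\Delta]=\R c.
\end{equation}
Let $u\in\Delta$. If $u\in E+\R p$, then $[f,u]\in\R c$, because $[f,c]=0$ and $[f,p]=[e,q]=0$. Otherwise $p\notin E+\R u$, and \eqref{e det} gives $[f,u]\in E+\R u$. The operator $\ad_f$ is nilpotent and preserves $E$. Hence $[f,u]\in E\cap\g^2=\R c$, which proves \eqref{e rankone}.

Let $V$ be the span of all the vectors $f$ obtained in this way. Any two of them, $f$ and $\hat f$, commute. Indeed, if $[f,\hat f]\neq0$, then by \eqref{e rankone} this vector spans both $[f,\Delta]$ and $[\hat f,\Delta]$, and it commutes with both $f$ and $\hat f$. Hence
\[
[e,[f,\hat f]]=[[e,f],\hat f]+[f,[e,\hat f]]=0,
\]
which contradicts $p\neq0$. So $V$ is abelian. It meets every good plane non-trivially, and $V\neq\Delta$. Therefore $V$ is a hyperplane of $\Delta$.

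Each good plane meets $V$ exactly in its line $\R f$, and $[f,[f,\Delta]]=0$. Since good planes are dense, we get $[Y,[Y,\Delta]]=0$ for all $Y\in V$. Fix $e\in\Delta\setminus V$. Neither $V$ nor $e$ alone generates $\g$, so $e\notin V+\g^2$ and $V\not\subseteq\g^2$. By Lemma \ref{l abelian}, the $\ad_e$-invariant space $\fa:=\sum_j\ad_e^jV$ is abelian. Then $\R e\oplus\fa$ is a subalgebra containing $\Delta$, so it equals $\g$. This proves (ii).

\medskip
\emph{Case 2: $p$ and $q$ are linearly independent for some good pair.} We prove (iii). Let $e,f$ be any such pair, let $\fh$ be the subalgebra it generates, and let $\fz$ be the centralizer of $\fh$ in $\g$. Lemma \ref{l serre} applies to every basis of $\Span\{e,f\}$, so $\ad_x^2c=0$ for all $x$ in this plane. Polarizing, and using $[f,p]=[e,q]$, we get $\fh^4=0$. Thus $\fh$ is the Lie algebra of $F_{23}$.

We claim that $\g=\fh+\fz$. Since $\fh+\fz$ is a subalgebra, it suffices to show that it contains each $u\in\Delta\setminus\fh$. The vectors $p,q$ are independent modulo $E+\R u$. By \eqref{e det} and unique factorization, there is $\kappa\in\R$ such that
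\[
[e,u]-\kappa p\in E+\R u,\qquad [f,u]-\kappa q\in E+\R u.
\]
The operators $\ad_e$ and $\ad_f$ are nilpotent and preserve $\fh$, so the coefficients of $u$ in these two vectors vanish. Hence $[e,u-\kappa c]$ and $[f,u-\kappa c]$ lie in $E\cap\g^2=\R c$. Adding to $u-\kappa c$ a suitable combination of $e$ and $f$, we obtain an element of $\fz$. This proves the claim.

It follows that $\fz$ is an ideal of codimension $3$, that $c\notin\fz$, and that the centralizer of $e$ is $\R e+\fz$. Let $x\in\Delta$ and set $\hat f:=f+\tau x$, with $\tau\neq0$ small. The above argument applies to the pair $e,\hat f$ too. So its centralizer $\hat\fz$ has codimension $3$, and it is contained in $\R e+\fz$. Since $\fz$ is an ideal and $[e,\hat f]\notin\fz$, we have in fact $\hat\fz\subseteq\fz$, hence $\hat\fz=\fz$. Thus $\fz$ commutes with $x$. As $x\in\Delta$ was arbitrary, $\fz$ is central, and $\g\simeq\fh\times\R^k$. This proves (iii).
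\end{proof}

\section{Asymptotic cones and tangent cones}\label{s cones}

\begin{lemma}\label{l contraction}
Let $\g=\bigoplus_jW_j$ be a decomposition into vector subspaces, and let $\delta_t$ be the multiplication by $t^j$ on $W_j$. Let $H\in S^2\g$ have a complete system of real polynomials. Assume that, for some integer $m$, both
\[
[x,x']_t:=\delta_t[\delta_t^{-1}x,\delta_t^{-1}x']\qquad\text{and}\qquad H_t:=t^{-m}\delta_tH
\]
are polynomial in $t$. Then $H_0$ has a complete system of real polynomials on the cotangent bundle of the group of $(\g,[\cdot,\cdot]_0)$.
\end{lemma}

\begin{proof}
Identify the groups of all the algebras $(\g,[\cdot,\cdot]_t)$ with $\g$, through exponential coordinates. By the Baker--Campbell--Hausdorff formula, the left-invariant extension of $H_t$ is polynomial in $t$ and in the coordinates. For $t\neq0$ the map $\delta_t$ is a group isomorphism, so its cotangent lift carries the given complete system to one for $H_t$. The new integrals are Laurent polynomials in $t$. We multiply them by a power of $t$ and apply Corollary \ref{c limit}.
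\end{proof}

\begin{proof}[Proof of Corollary \ref{c nometric}]
By Proposition \ref{p analytic}, $H$ has a complete system of real polynomials. Apply Lemma \ref{l contraction} with $W_1$ a central line, $W_0$ a complement and $m=0$. The limit algebra is $(\g/W_1)\times\R$, and $H_0$ is the image of $H$ in $S^2(\g/W_1)$. Every quotient $\fq$ of $\g$ is reached by dividing repeatedly by central lines. So the image of $H$ in $S^2\fq$ has a complete system of polynomials for the algebra $\fq\times\R^k$, where $k=n-\dim\fq$.

Apply the lemma once more, with $m=2$. This time let $W_j$ be a complement of $\fq^{j+1}$ in $\fq^j$, and add $\R^k$ to $W_1$. The limit algebra is $\gr\fq\times\R^k$. Since $\Delta$ projects onto $\fq/\fq^2$, the limit Hamiltonian is $\frac12(h_{X_1}^2+h_{X_2}^2)$ for a basis $X_1,X_2$ of the first layer of $\gr\fq$. Proposition \ref{p rank2} gives the first assertion.

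For the second one, consider the graded algebra with basis $X_1,X_2,Y_1,\dots,Y_4$ and non-trivial brackets
\begin{equation}\label{e parabolic}
[X_1,X_2]=Y_1,\qquad[X_1,Y_1]=Y_2,\qquad[X_2,Y_1]=Y_3,\qquad[X_1,Y_2]=Y_4.
\end{equation}
It is not $\mathfrak j_6$, since its third layer has dimension $2$. It is not $\mathfrak k_6$, since $\ad_{X_2}^2Y_1=0$, whereas in $\mathfrak k_6$ the map $\ad_x^2$ is non-zero on the second layer for every $x\neq0$ in the first layer. So the product of its group with $\R^{n-6}$ has no integrable left-invariant structure.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c manifolds}]
Let $X_1,X_2$ be an orthonormal frame near $x_0$. Take privileged coordinates $x_j$ centered at $x_0$, with weights $1\leq w_j\leq s$, and let $\nu_j$ be the conjugate momenta. We recall the following from \cite{Bellaiche}. The coefficient of $\partial_{x_j}$ in $X_i$ has weighted order at least $w_j-1$. The terms of order $w_j-1$ define vector fields $\hat X_1,\hat X_2$. Since the growth vector is locally constant, these form a left-invariant orthonormal frame of a Carnot group with polynomial group law on $\R^n$, which is the tangent cone. Let $\hat H$ be its normal Hamiltonian.

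Consider the substitution
\[
x_j\mapsto t^{w_j}x_j,\qquad \nu_j\mapsto t^{s+1-w_j}\nu_j.
\]
All the exponents are positive, so it maps formal series in $(x,\nu)$ injectively into $\R[x,\nu][[t]]$. It multiplies the symplectic form by $t^{s+1}$, and it turns the Taylor series of $H$ into $t^{2s}(\hat H+O(t))$. Some maximal minor of the Jacobian matrix of the prime integrals restricts to a non-zero analytic function on $T^*_{x_0}M$, so it has a non-zero Taylor series at the origin. Therefore the Taylor series of the integrals become a complete system for $\hat H+O(t)$. By Corollary \ref{c limit} the tangent cone is integrable, and Theorem \ref{t rank2} applies.
\end{proof}

\section{Examples}\label{s examples}

\subsection{Rank two in low dimension}
There are three Carnot groups with growth vector $(2,3,5,6)$, called elliptic, parabolic and hyperbolic in \cite{KVL}. The elliptic one is $K_6$, and the parabolic one is given by \eqref{e parabolic}. Up to automorphisms, the elliptic group has exactly one integrable structure of rank $2$. By Corollary \ref{c nometric}, the other two have no integrable left-invariant structure of any rank. The same holds for every Carnot group whose growth vector starts with $(2,3,5,7)$ or $(2,3,5,8)$.

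\subsection{Metabelian groups of rank two}
For $n\geq7$ we have $[\sigma^2E_3,\sigma^3E_2]=-\sigma^5E_1\neq0$ in $\mathfrak k_n$, so $K_n$ is not metabelian. Hence the integrable metabelian nilpotent groups of rank $2$ are the jet spaces $J_n$, the Cartan group $K_5$, and the group $K_6$, which is called $N_{6,2,5a^*}$ in \cite{BLP}. All of them appear in \cite{BLP}, so in rank $2$ the list of integrable examples given there is complete.

\subsection{Engel-type groups}
For $m\geq2$ the Engel-type group $\Eng(m)$ has step $3$ and coadjoint orbits of dimension $2m$. So it satisfies none of the conditions of Theorem \ref{t generic}, and almost every metric on its first layer is non-integrable. Its standard metric is integrable by \cite{BLP}. Thus the exceptional set in Theorem \ref{t generic} can be non-empty in arbitrarily large rank. We do not determine this set in rank larger than $2$.

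\subsection{Free nilpotent groups}
Let $G$ be a free nilpotent group with an integrable left-invariant structure of any rank. Lemma \ref{l contraction}, applied to the layers of $\g$, gives an integrable metric on the first layer. The automorphisms of $G$ act transitively on the metrics of the first layer, so all of them are integrable. By Theorem \ref{t generic}, either $G$ has step at most $2$ or $G=F_{23}$. Conversely, on these groups every left-invariant structure is integrable.

\appendix

\section{Proof of Proposition \ref{p analytic}}\label{s appendix}

Let $\mathcal K_d$ be the space of complex-valued real-analytic prime integrals of $H$ that are homogeneous polynomials of degree $d$ on each fiber of $T^*G$. We first prove that its elements are polynomial. The interpolation idea in Step 1 is taken from \cite{KM}.

\emph{Step 1: $\mathcal K_d$ has finite dimension.} Let $\Exp_g:T_g^*G\to G$ be the projection of the time-one flow of $H$. By Agrachev's theorem on the existence of smooth points \cite[Theorem 1]{Agrachev}, the map $\Exp_1$ is a local diffeomorphism on a non-empty open set. In this set choose $\lambda_1,\dots,\lambda_m$ such that no non-zero homogeneous polynomial of degree $d$ vanishes at all of them. This is an open condition on the $\lambda_i$'s. Set $g_i:=\Exp_1(\lambda_i)$. By the implicit function theorem, for $g$ near $1$ there are $\lambda_i(g)\in T_g^*G$, close to $\lambda_i$, with $\Exp_g(\lambda_i(g))=g_i$.

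Assume that $F\in\mathcal K_d$ vanishes on the fibers over $g_1,\dots,g_m$. Being a prime integral, $F$ vanishes at each $\lambda_i(g)$, and hence on $T_g^*G$ for all $g$ near $1$. By analyticity $F=0$. So $\mathcal K_d$ embeds in a finite-dimensional space.

\emph{Step 2: the elements of $\mathcal K_d$ are polynomial.} The group $G$ acts on $\mathcal K_d$ by left translations. Since $\g$ is nilpotent, $\mathcal K_d$ is a sum of generalized weight spaces, each of which contains a common eigenvector. Such an eigenvector has the form $F(g,\lambda)=\exp(\chi(g))R(\lambda)$, where $\chi:G\to\CC$ is a homomorphism and $0\neq R\in S(\g_\CC)$. By \eqref{e H}, the equation $\{H,F\}=0$ reads
\begin{equation}\label{e darboux}
\{H,R\}=-h_vR,\qquad v:=\sum_i\chi_*(X_i)X_i.
\end{equation}

Fix a basis of $\g$ adapted to the lower central series, and give weight $j$ to its vectors in $\g^j\setminus\g^{j+1}$. Let $w(R)$ be the least weight of a monomial of $R$. Then
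\[
w(RR')=w(R)+w(R'),\qquad w(\{R,R'\})\geq w(R)+w(R').
\]
So the left-hand side of \eqref{e darboux} has weight at least $w(R)+2$. Suppose $\chi\neq0$. The conjugate character, extended $\CC$-linearly, takes the value $\sum_i|\chi_*(X_i)|^2>0$ at $v$. Hence $v\notin\g_\CC^2$, and the right-hand side has weight $w(R)+1$, a contradiction.

Therefore all the weights of $\mathcal K_d$ are zero, and $\g$ acts by nilpotent operators. The matrix coefficients of the representation are then polynomial on $G$. Since $F(g,\lambda)$ is the value at $(1,\lambda)$ of the translate of $F$ by $g$, every $F\in\mathcal K_d$ is polynomial.

\emph{Step 3: conclusion.} Let $F_1,\dots,F_n$ be a real-analytic complete system for $H$. The map $(g,\lambda)\mapsto(g,t\lambda)$ rescales both $H$ and the symplectic form. So the Taylor series in $t$ of the functions $F_i(g,t\lambda)$ commute with each other and with $H$. By analyticity, their differentials are independent. The coefficient of $t^d$ in each series belongs to $\mathcal K_d$, so it is a real polynomial. Corollary \ref{c limit} now gives a complete system of real polynomials for $H$. \qed

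\end{document}
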